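# Mass erasure and collective tree exploration with face-to-face communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** A team of $k$ robots starts at the root of an unknown tree with $n$ nodes and height $D$, and has to visit every node. We assume that robots can exchange information only when they stand at the same node, and that they cannot leave anything on the tree. We give a deterministic algorithm which finishes in $O((n/k+D)\log^2k)$ synchronous rounds, and is therefore $O(\log^2k)$-competitive. The best published ratio without global communication was $O(k/\log k)$, and it uses a whiteboard at every node. Our ratio equals the best published ratio for unrestricted communication.

The algorithm applies mass erasure at all length scales. Subtrees of small mass are cut off and handed to single robots, and the remaining subtrees receive teams whose sizes are their erased masses. The atoms which mass erasure creates at branch points then supply the spare robots needed to reunite the teams.

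## 1 Introduction

In this paper we use *mass erasure*, a trimming operation from the theory of measured $\mathbb R$-trees [DW26, G26], to study a problem in distributed computing. We ask whether robots that can talk only when they meet are able to explore an unknown tree almost as fast as robots that hold a map. We show that they are, up to a factor polylogarithmic in the number of robots.

Collective tree exploration was introduced by Fraigniaud, Gąsieniec, Kowalski and Pelc [FGKP06], with the role of communication as a central theme. They proved that $k$ robots which never communicate have competitive ratio $\Omega(k)$, and that whiteboards at the nodes allow the ratio $O(k/\log k)$. Dynia, Łopuszański and Schindelhauer [DLS07] proved the lower bound $\Omega(\log k/\log\log k)$, which holds even when all robots share all information instantly. In this *complete communication* model, the upper bound was improved by Cosson [C24], and then by Cosson and Massoulié to $O(\sqrt k)$ [CM24] and recently to $O(\log^2k)$ [CM26]. See [CHMV26] for a current overview.

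Much less is known when communication is local. With whiteboards, the best published ratio is still $O(k/\log k)$. It was extended to asynchronous robots in [CM25], where an exponential gap between distributed and centralized exploration is conjectured. We work in the weaker *face-to-face* model, which has no whiteboards. Here Dereniowski, Disser, Kosowski, Pająk and Uznański [DDKPU15] explore in $O(D)$ rounds, but need $k\ge Dn^{c}$ robots for some $c>1$. Robots with short-range communication are also studied in [DKMS06], with a ratio that depends on the tree. We know of no earlier face-to-face algorithm with ratio $o(k/\log k)$ on all trees.

Mass erasure is due to Duquesne and Winkel [DW26]. It deletes all fringe subtrees of mass less than $h$, and lowers the mass of every other fringe subtree by exactly $h$. Glückstad [G26] extends it to infinite measures by cutting the tree at finitely many points and representing the removed parts by point masses. We take from these works both the operation and the use of cut-off points. None of their theorems is needed, and our proofs are self-contained.

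Several other ingredients have precedents. Distributing robots according to a flow which minimizes a convex edge cost is the method of [CM24]. To our knowledge [CM26] also uses a cost of power type, and we claim no novelty for that choice. Freezing a subtree while one robot searches it comes from the tree-mining game of [C24]. A recursion over length scales appears in [OS14], and the special treatment of a dominant subtree is in the spirit of heavy paths [ST83]. Our contribution is a recursion in which every team works from the state of its own subtree alone, together with a method for reuniting teams without marks on the tree.

Section 2 contains the model, the results and an outline of the method. Section 3 sets up the masses. Section 4 analyses the recursion as if a central planner ran it, and Section 5 shows that robots can carry it out face to face.

## 2 Main definitions and results

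### 2.1 Exploration with face-to-face communication

*Trees:* Let $T$ be a finite tree with root $\rho$, graph distance $d$, $n\ge2$ nodes and height $D$. The children of every node are ordered, so a node is named by the sequence of child numbers leading to it. We write $\theta_v$ for the set consisting of $v$ and its descendants.

**Definition 2.1 (Face-to-face algorithms).** Robots numbered $1,\dots,k$ start at $\rho$. They know $k$ and nothing about $T$. In each round, every robot

1. sees the number of children of its current node;
2. exchanges information with the robots at the same node;
3. stays where it is, or crosses one edge.

Nothing can be stored at a node, and robots passing each other on an edge notice nothing. Memory and computation are not restricted.

Robots that know $T$ need $\Theta(n/k+D)$ rounds to visit it [FGKP06]. An algorithm is thus $O(c(k))$*-competitive* if it always finishes within $O(c(k)(n/k+D))$ rounds.

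### 2.2 Mass erasure on finite trees

Let $\mu$ be a finite measure on $T$, and write $\mu_v=\mu(\theta_v)$. The $h$-mass-erased subtree consists of the root and the nodes with $\mu_v\ge h$. The erased measure is determined by $\mathscr E_h\mu(\theta_v)=(\mu_v-h)_+$. If a mass $m$ splits into parts $m_1,\dots,m_P\ge h$, then

$$(m-h)-\sum_{i=1}^P(m_i-h)=(P-1)h. \tag{2.1}$$

So the erased measure has an atom of size at least $h$ wherever the erased subtree branches. In our algorithm, a subtree of mass $m$ is explored by $\lfloor m\rfloor-h$ robots. By (2.1), at least $h$ robots are left over whenever a team splits.

### 2.3 Main results

**Theorem 2.2 (Exploration).** *For every $k\ge2$ there is a deterministic face-to-face algorithm with the following property. On every tree with $n$ nodes and height $D$, the robots visit all nodes, return to the root and stop within*

$$O\big((n/k+D)\log^2k\big)$$

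*rounds. The implied constant is absolute.*

By Theorem 2.2 and [DLS07], the optimal deterministic ratios for face-to-face and for complete communication both lie between $\Omega(\log k/\log\log k)$ and $O(\log^2k)$. For synchronous robots there is therefore no exponential gap between them.

The same algorithm solves the *dispersion* problem of [AM18] from the root, in time nearly linear in the height.

**Corollary 2.3 (Dispersion).** *If $2\le k\le n$, a deterministic face-to-face algorithm places the robots on $k$ distinct nodes within $O(D\log^2k)$ rounds.*

**Remark 2.4.** We do not claim that the exponent $2$ is optimal. Our proof uses the common clock, and says nothing about the asynchronous model of [CM25]. ∘

### 2.4 Techniques and cut-off points

*Erasure at every scale:* The robots maintain a slowly growing subtree, the *core*, and a flow of mass through it. A team responsible for a subtree of height about $2^j$ cuts this subtree where the mass becomes small or the scale drops. Cut-off points of small mass are handed to single robots. The other cut-off points receive subteams, which work recursively and in isolation. Proposition 4.5 shows that either the core moves away from the root or the single robots make many discoveries.

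*Reuniting a team:* A team of mass $m$ at scale $2^j$ is given time proportional to $2^j\ln m$. A subteam with at most three quarters of the mass then has enough spare time to walk back to an agreed node. A subteam with almost all of the mass does not. Nor can the others simply walk to it, since they do not know where it has gone. We solve this with $h=\lceil\log_2k\rceil$ *guides*, supplied by (2.1). They leave the large subteam one at a time, each with more recent news of its position. The large subteam then has to wait for only $O(2^{j-h})$ rounds, which it can afford.

## 3 States, resistances and masses

Throughout Sections 3–5.2 we assume $k\ge32$ and set

$$h=\lceil\log_2k\rceil,\qquad \varepsilon=1/h.$$

Then $h\ge5$, $4h\le k$ and $k^\varepsilon\le2$. We work on a finite ordered rooted tree $\mathcal T$ in which every node has at most $k$ children. It is obtained from $T$ in Section 5.3.

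### 3.1 States

**Definition 3.1 (States).** A *state* consists of a set $E\subseteq\mathcal T$ of *scanned* nodes, a rooted subtree $C$ called the *core*, and *lengths* $\lambda_v\ge4$ for $v\in C$. A node $v$ is *finished* if $\theta_v\subseteq E$. A node of $C$ is *inner* if it has a child in $C$, and is a *tip* otherwise. We require that

1. every inner node is scanned, and all its children lie in $C$;
2. for every tip $\ell$, the set $E\cap\theta_\ell$ is a possibly empty initial segment of $\theta_\ell$ in depth-first preorder;
3. $\lambda_v\le8$ for every unfinished $v\in C$, and the length of an unfinished tip is a multiple of $1/h$ smaller than $8$.

For an unfinished node $v$, let $\operatorname{next}(v)$ be the first unscanned node of $\theta_v$ in preorder. The *lead* of an unfinished tip $\ell$ is $d(\ell,\operatorname{next}(\ell))$.

States are changed by three operations.

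- To *scan* below an unfinished tip $\ell$, add $\operatorname{next}(\ell)$ to $E$.
- To *stretch* a finished node $v\in C$, increase $\lambda_v$.
- To *advance* an unfinished tip $\ell$, add $1/h$ to $\lambda_\ell$. If $\lambda_\ell$ has reached $8$, also *open* $\ell$ as follows. Add $\ell$ to $E$ if necessary. If $\ell$ has $g\ge1$ children, add them to $C$ with length $4$ and reset $\lambda_\ell$ to $8-4g^{-\varepsilon}$.

Define the *resistances* $S_v$ and $R_v$ of core nodes recursively. Let $S_\ell=0$ for tips, and

$$R_v=\lambda_v+S_v,\qquad S_u=\Big(\sum_{c\text{ child of }u}R_c^{-h}\Big)^{-1/h}\quad\text{for inner }u. \tag{3.1}$$

**Lemma 3.2.**

1. *If $u$ is inner with child $c$, then $2\le S_u\le R_c$.*
2. *The three operations map states to states, and decrease no $R_v$ or $S_v$. Advancing $\ell$ increases $R_\ell$ by exactly $1/h$.*
3. *If $v\in C$ is unfinished, some path of unfinished nodes from $v$ down to a tip has at least $R_v/8$ nodes.*
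4. *A scan below $\ell$ raises its lead by at most one. If $\ell$ is opened and had positive lead, the child towards $\operatorname{next}(\ell)$ inherits this next node. Every other unfinished tip created by an opening has lead $0$.*

*Proof.* For (1), the sum in (3.1) has at most $k$ terms, each at most $4^{-h}$. Hence $S_u\ge4k^{-\varepsilon}\ge2$. The upper bound follows by keeping one term.

For (2), an initial segment of $\theta_\ell$ restricts to an initial segment in the subtree of each child. An opening with $g\ge1$ children sets $S_\ell=4g^{-\varepsilon}\le4$, so it keeps $R_\ell=8$ and leaves $\lambda_\ell\in[4,8]$. The rest follows since (3.1) is monotone.

For (3), an unfinished inner node is scanned and so has an unfinished child. Follow such children to a tip. By (1), $R_v$ is at most the sum of the lengths on this path, and each is at most $8$.

For (4), depth increases by at most one between consecutive nodes in preorder. When $\ell$ is opened, the subtrees of the children before $\operatorname{next}(\ell)$ are finished, and those after it are entirely unscanned. ∎

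### 3.2 Masses

For a child $c$ of an inner node $u$, let $p_c=(S_u/R_c)^h$ be its *share*. The shares of the children of $u$ sum to one. Given $v\in C$ and $m\in(0,k]$, we spread the mass $m$ over $C\cap\theta_v$ by setting $\mu_v=m$ and $\mu_c=p_c\mu_u$. Then

$$\mu_c^\varepsilon R_c=\mu_u^\varepsilon S_u. \tag{3.2}$$

We first show that resistance controls the height of a mass-erased subtree.

**Lemma 3.3.** *If $u\in C\cap\theta_v$ and $w\in C\cap\theta_u$ with $\mu_w\ge1$, then $d(u,w)\le S_u/2$.*

*Proof.* Sum (3.2) along the path $(u,w]$, on which all masses are at least $1$:

$$4\,d(u,w)\le\sum_{y\in(u,w]}\mu_y^\varepsilon\lambda_y=\mu_u^\varepsilon S_u-\mu_w^\varepsilon S_w\le2S_u.\qquad∎$$

In the next lemma, shares and masses are those before the increase. Its second part is a classical comparison of means; see [HLP52, Chapter III].

**Lemma 3.4 (Increments).** *Let $u$ be inner. Suppose that $R_c$ increases by $\Delta_c\ge0$ for each child $c$, and let $\Delta$ be the resulting increase of $S_u$. Then*

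1. $\Delta\le\sum_cp_c^{1+\varepsilon}\Delta_c$;
2. *for every $a\ge(h+1)/(\mu_u^\varepsilon S_u)$,*
$$\mu_u\exp(-a\mu_u^\varepsilon\Delta)\le\sum_c\mu_c\exp(-a\mu_c^\varepsilon\Delta_c).$$

*Proof.* Put $R_c'=R_c+\Delta_c$. Hölder's inequality gives

$$1=\sum_cp_c\le\Big(\sum_cp_c^{1+\varepsilon}R_c'\Big)^{1/(1+\varepsilon)}\Big(\sum_c(R_c')^{-h}\Big)^{\varepsilon/(1+\varepsilon)},$$

that is, $S_u+\Delta\le\sum_cp_c^{1+\varepsilon}R_c'$. Since $p_c^\varepsilon R_c=S_u$, this is (1).

For (2), let $V=\mu_u^\varepsilon S_u$ and $f(t)=(1+t/V)^{-h}$ for $t\ge0$. By (3.1) and (3.2),

$$f(\mu_u^\varepsilon\Delta)=\sum_cp_cf(\mu_c^\varepsilon\Delta_c).$$

Define $\psi$ on $(0,1]$ by $\psi(f(t))=e^{-at}$. Then

$$\psi'(f(t))=\frac{aV}{h}\,e^{-at}(1+t/V)^{h+1},$$

which is non-increasing in $t$ because $a\ge(h+1)/V$. As $f$ is decreasing, $\psi$ is convex. Apply Jensen's inequality and multiply by $\mu_u$. ∎

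## 4 Mass erasure with a central planner

### 4.1 The recursion

The recursion places *locks* on certain nodes outside the core. A lock reserves a subtree for a single robot. A tip is *locked* if its subtree contains a lock, and *free* otherwise. A *call* is a triple $(j,v,m)$, consisting of an integer *level* $j\ge0$, a node $v\in C$ and a mass $m$. The locks present in $\theta_v$ when the call begins are said to be *inherited*.

**Definition 4.1 (Admissible calls).** The call $(j,v,m)$ is *admissible* if, when it begins,

- (a) $4h\le m\le k$ and $2^j<R_v\le11\cdot2^j$;
- (b) every free unfinished tip in $\theta_v$ has lead at most $5\cdot2^j$;
- (c) every lock in $\theta_v$ lies on the path from an unfinished tip $\ell$ to $\operatorname{next}(\ell)$, at distance more than $2^j$ from $\ell$.

Let $\Phi(w)$ be the number of scanned nodes in $\theta_w$ plus the number of finished nodes in $\theta_w$. A *job* of level $j$ at $w$ scans $\operatorname{next}(w)$ repeatedly, and stops as soon as $\Phi(w)$ has increased by at least $2^j/8$. It makes at most $2^j$ scans.

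**Algorithm 4.2.** The call $(j,v,m)$ proceeds as follows. The masses and classifications in Steps 1 and 2 are computed once, when the call begins.

1. *Erasure.* Spread the mass $m$ from $v$. A node $u\in C\cap\theta_v$ is *retained* if every node $y$ on the path $[v,u]$ is unfinished and has $\mu_y\ge8h$ and $S_y>2^j$. The *cut-off points* are the non-retained children of retained nodes. If $v$ is not retained, it is the only cut-off point. A cut-off point $c$ is
   - *dead* if it is finished;
   - *light* if it is unfinished and $\mu_c<8h$;
   - *heavy* otherwise, in which case $S_c\le2^j$.

2. *Sites.* For each free unfinished tip $\ell\in\theta_v$ with lead greater than $2^{j+1}$, place a new lock on the ancestor of $\operatorname{next}(\ell)$ at distance $2^j$ from it. The *sites* are the new locks, together with the light points whose subtrees contain no lock, inherited or new. Let $N$ be the number of sites.

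3. *Crowded case.* If $N>m/(4h)$, do a job of level $j$ at each of the first $\lceil m/(4h)\rceil$ sites in preorder. Remove the new locks and stop.

4. *Otherwise,* stretch each dead point $c$ by $\mu_c^{-\varepsilon}2^j/h$. For each heavy point $c$, set
$$m_c=(1-2hN/m)\,\mu_c .$$
If $j=0$, advance $c$. If $j\ge1$, run the call $(j-1,c,m_c)$ twice in succession. Finally, do a job of level $j$ at every site and remove the new locks.

Retained nodes are inner. Hence every tip in $\theta_v$ lies in the subtree of exactly one cut-off point, and the masses of the cut-off points sum to $m$. The sites have disjoint subtrees. For $j=0$, a heavy point is a tip by Lemma 3.2(1), so it can be advanced. A call reads and changes only the part of the state in $\theta_v$.

**Proposition 4.3 (Properties of calls).** *An admissible call $(j,v,m)$ is well defined, and all its subcalls are admissible. During the call,*

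1. *$R_v$, and $S_u$ for each retained $u$, increase by at most $2^j/h$;*
2. *every new tip is within distance $2^j$ of the original tip from which it descends, and the tip carrying a given inherited lock always has the same next node;*
3. *the largest lead of an unfinished tip in $\theta_v$ carrying no inherited lock, taken to be $0$ if there is none, increases by at most $2^j$.*

*Proof.* We use induction on $j$. Every cut-off point has $R_c>2^j$. This follows from (a) if $c=v$, and from Lemma 3.2(1) otherwise.

*Subcalls.* Let $j\ge1$, and let $c$ be heavy in Step 4. Then $4h\le\mu_c/2\le m_c\le k$ and $R_c\le8+2^j\le10\cdot2^{j-1}$. After Step 2, free tips have lead at most $4\cdot2^{j-1}$, and every lock is at distance more than $2\cdot2^{j-1}$ from its tip. So the first subcall is admissible. By (1)–(3) at level $j-1$, each of the last three bounds worsens by at most $2^{j-1}$ during it. So the second subcall is admissible as well.

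*Jobs.* By (2) at level $j-1$, or by Lemma 3.2(4) if $j=0$, nothing is scanned in the subtree of a new lock before its job. This subtree contains $2^j+1$ unfinished nodes on the path to its next node. The subtree of a light site contains at least $2^j/8$ unfinished nodes, by Lemma 3.2(3). So every job reaches its quota. Each node it scans is the next node of a tip, so it consists of permitted operations.

*Statement (1).* In the crowded case no resistance changes. Otherwise, let $\Delta_y$ be the increase of $R_y$. Light points have $\Delta_c=0$. Heavy points have $\Delta_c\le2^j/h$, by induction or by Lemma 3.2(2). A dead child $c$ of a retained node $u$ has

$$p_c^\varepsilon\Delta_c=\mu_u^{-\varepsilon}2^j/h\le2^j/h.$$

The lengths of retained nodes do not change. Applying Lemma 3.4(1) from the cut-off points up to $v$ therefore gives the claim. If $v$ itself is dead, then $\Delta_v=m^{-\varepsilon}2^j/h\le2^j/h$.

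*Statement (2).* The distance bound holds for $j=0$ and doubles with the level. By (c), the core thus never reaches an inherited lock. No job of the call scans below a tip carrying such a lock. Subcalls preserve its next node by induction, and openings do so by Lemma 3.2(4).

*Statement (3).* A tip carrying a new lock, or lying in the subtree of a light site, receives at most $2^j$ scans. The largest lead among the free tips below a heavy point grows by at most $2^{j-1}$ in each subcall. For $j=0$ it does not grow, by Lemma 3.2(4). All other leads are unchanged. ∎

### 4.2 Distances

Suppose that $\mathcal T$ begins with a path of $2^J$ nodes, the *stem*, whose last node has the single child $\rho$. Start from the state in which $E$ is the stem, $C$ is the stem together with $\rho$, all lengths are $4$, and there are no locks. The *initial call* of level $J$ has mass $k$ and is made at the root of $\mathcal T$. The resistance there is $4(2^J+1)$, so this call is admissible. From now on, every call considered is an initial call or is nested in one. Set $K=400$.

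**Lemma 4.4.** *At the end of a call $(j,v,m)$, any two nodes of $C\cap\theta_v$ are at distance at most $K2^j$. A robot starting at any of them can visit, in order, the nodes scanned by one job of this call and return within $K2^j$ rounds.*

*Proof.* We first show that at all times

$$d(u,w)\le7S_u\qquad\text{for all }u\in C\text{ and }w\in C\cap\theta_u. \tag{4.1}$$

This holds initially and $S_u$ never decreases. So it suffices to consider a child $w$ of a tip $\ell$ which is being opened. For $u=\ell$ use $S_\ell\ge2$.

Let $v_J,\dots,v_0$ be the nodes of the nested calls in progress, and put $v_{-1}=\ell$. Then $v_{i-1}$ is a heavy point of the call of level $i$. Lemma 3.3 and (a) give $d(v_i,v_{i-1})\le\frac{11}2\,2^i$. A strict ancestor $u$ of $\ell$ was retained in one of these calls, say at level $i$. At that time $S_u>2^i$ and $d(u,v_{i-1})\le S_u/2$, and both inequalities remain true. Hence

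$$d(u,w)\le\tfrac12S_u+\tfrac{11}2\sum_{i'<i}2^{i'}+1\le7S_u,$$

which proves (4.1).

During the call $(j,v,m)$ we have $S_v\le12\cdot2^j$. So $C\cap\theta_v$ lies within distance $84\cdot2^j$ of $v$, which gives the first statement.

By (b) and Lemma 3.2(4), the nodes scanned by a job lie within distance $90\cdot2^j$ of $v$. Between two consecutive scans, the robot moves upwards only out of nodes which the earlier scan has just finished. These are counted in the quota, so there are fewer than $2^j/8$ such moves before the last scan. The tour from $v$ back to $v$ thus has length at most $182\cdot2^j$. Walking to $v$ and back adds at most $168\cdot2^j$. ∎

### 4.3 Progress

For a call $X$ of level $j$, let $L(X)$ be the number of inherited locks. Let

$$W(X)=\sum_{\text{jobs}}2^{\,i-j},$$

where the sum is over all jobs done in $X$ or in calls nested in it, and $i$ is the level of the job.

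**Proposition 4.5 (Progress inequality).** *If $R_v$ increases by $\Delta$ during the call $X=(j,v,m)$, then*

$$m\exp\big(-(h+1)2^{-j}m^\varepsilon\Delta\big)\le\frac me+8h\,L(X)+10h\,W(X). \tag{4.2}$$

*Proof.* We use induction on $j$. In the crowded case $m\le4hW(X)$, which suffices.

Otherwise, put $a=(h+1)2^{-j}$, and let $\Delta_c$ be the increase of $R_c$. A retained node $u$ has $\mu_u^\varepsilon S_u>2^j$, and its length does not change. We may therefore apply Lemma 3.4(2) at every retained node, which gives

$$m\exp(-am^\varepsilon\Delta)\le\sum_{c\text{ cut-off point}}\mu_c\exp(-a\mu_c^\varepsilon\Delta_c).$$

If $c$ is dead, or if $c$ is heavy and $j=0$, then $\mu_c^\varepsilon\Delta_c\ge2^j/h$. Its term is then at most $\mu_c/e$. If $c$ is light, its term is at most $8h$.

Suppose that $c$ is heavy and $j\ge1$. Let $X_c',X_c''$ be its subcalls, with increments $\Delta_c',\Delta_c''$. Both inherit the same number $L_c$ of locks. Since $m_c\le\mu_c$, the inequality of arithmetic and geometric means gives

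$$\mu_ce^{-a\mu_c^\varepsilon\Delta_c}\le(\mu_c-m_c)+\frac{m_c}2\Big(e^{-2am_c^\varepsilon\Delta_c'}+e^{-2am_c^\varepsilon\Delta_c''}\Big).$$

As $2a=(h+1)2^{-(j-1)}$, the induction hypothesis bounds the right-hand side by

$$(\mu_c-m_c)+\frac{\mu_c}e+8hL_c+5h\big(W(X_c')+W(X_c'')\big).$$

It remains to sum over $c$. The differences $\mu_c-m_c$ sum to at most $2hN$. Each light point is a site or has a lock in its subtree, so the number of light points plus $\sum_cL_c$ is at most $L(X)+N$. Finally,

$$W(X)=N+\tfrac12\sum_c\big(W(X_c')+W(X_c'')\big),$$

where sums over subcalls are empty if $j=0$. The total is at most

$$\frac me+2hN+8h\big(L(X)+N\big)+10h\big(W(X)-N\big),$$

which is the right-hand side of (4.2). ∎

**Corollary 4.6.** *Suppose that $\rho$ is unfinished after the initial call of level $J$. Let $s$ be the number of scanned nodes in $\theta_\rho$, and let $H$ be the height of $C\cap\theta_\rho$. Then*

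$$2^J\le1000\,h\,(H+1+s/k).$$

*Proof.* No stem node is ever finished, so the stem keeps its lengths. By Lemma 3.2(3), $\Delta\le R_\rho\le8(H+1)$. A job of level $i$ raises $\Phi(\rho)$ by at least $2^i/8$, and $\Phi(\rho)\le2s$. Hence $W\le16s2^{-J}$. Dividing (4.2) by $k$ gives

$$\exp\big(-32h(H+1)2^{-J}\big)\le e^{-1}+160\,h\,(s/k)\,2^{-J}.$$

If the claim failed, the left-hand side would exceed $0.9$ and the right-hand side would be less than $0.6$. ∎

## 5 Mass erasure in the face-to-face setting

### 5.1 Teams, deadlines and anchors

A call $(j,v,m)$ is given a team of $\lfloor m\rfloor-h$ *members* and exactly

$$\tau(j,m)=\lfloor20K\,2^j\ln m\rfloor\ge20K2^j$$

rounds. The time left over by the two subcalls at a heavy point $c$ is

$$\tau(j,m)-2\tau(j-1,m_c)\ge\lfloor20K\,2^j\ln(m/m_c)\rfloor. \tag{5.1}$$

The next lemma is the form of (2.1) that we need.

**Lemma 5.1 (Spare robots).** *A crowded call has a member for each of its jobs. Suppose that a call is not crowded and has $P$ heavy points, with $N+P\ge1$. Then it can give one member to each site and $\lfloor m_c\rfloor-h\ge1$ members to each heavy point, and keep at least $(N+P-1)h$ members.*

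*Proof.* Since $m\ge4h$, we have $\lceil m/(4h)\rceil\le m/2\le\lfloor m\rfloor-h$. In the second case $\sum_cm_c\le m-2hN$, so

$$N+\sum_c(\lfloor m_c\rfloor-h)\le\lfloor m\rfloor-(N+P)h.\qquad∎$$

For $v\in C$, start at $v$ and move to a child of share greater than $3/4$ for as long as there is one. We call the final node $z(v)$ the *anchor* of $v$. It depends only on the core and lengths in $\theta_v$. In a call which is not crowded and has level $j\ge1$, a heavy point $c$ is *dominant* if $\mu_c>3m/4$. Other calls have no dominant point.

**Lemma 5.2 (Stability of anchors).** *If $c$ is dominant, then $z(v)=z(c)$ when the call begins, and $z(c)\in\theta_{z(v)}$ when it ends.*

*Proof.* All shares on $(v,c]$ initially exceed $3/4$, which gives the first statement. Let $u\in[v,c)$, and let $y$ be a child of $u$ off this path. Initially $p_y<1/4$. The node $u$ is retained, so $S_u$ grows by a factor of at most $1+1/h$, by Proposition 4.3(1). Since $R_y$ does not decrease, at the end

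$$p_y<\tfrac14(1+1/h)^h<\tfrac34.$$

The path defining the final $z(v)$ therefore either stops on $[v,c)$ or passes through $c$. ∎

### 5.2 Carrying out a call

We say that a robot *knows the state* in $\theta_v$ if it knows the scanned nodes there and their numbers of children, together with the core, the lengths and the locks. This suffices to compute Steps 1 and 2 of Algorithm 4.2. Robots who stand together divide the tasks according to their numbers, and chance meetings are ignored. A team may be accompanied by any number of *passengers*. These take no part in the call, and may leave without affecting it.

**Proposition 5.3.** *Suppose that at time $t$ the members and passengers of a call $X=(j,v,m)$ stand at one node $a\in C\cap\theta_{z(v)}$ and know the state in $\theta_v$. Then they can carry out the call face to face, visiting every node that it scans. At time $t^*=t+\tau(j,m)$, the members and remaining passengers stand at one node $b$ and know the final state in $\theta_v$. In this state $b\in C\cap\theta_{z(v)}$.*

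*Proof.* We construct the protocol by induction on $j$. Allocate members as in Lemma 5.1. Different cut-off points have disjoint subtrees. By Proposition 4.3(2), subcalls do not change the subtree of a site. So the jobs and the heavy points may all be handled simultaneously, with the results of the jobs entered into the state at the end. Stretching needs no movement.

*The returning party.* Each robot with a job does it and returns to $a$. If $j=0$ and the call is not crowded, one robot visits each heavy point and returns. By Lemma 4.4 these trips take at most $K2^j$ rounds.

If there are subcalls, the subteam of each non-dominant heavy point $c$ walks to $z(c)$, carries out its two subcalls, and walks back to $a$. The first subcall ends in a valid starting position for the second. Since $\ln(4/3)>1/4$, the spare time (5.1) is at least $5K2^j$, of which the walks use at most $2K2^j$.

Call all these robots the *party*. We have shown that

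$$\text{the party is at }a\text{ by time }t^*-3K2^j. \tag{5.2}$$

*No dominant point.* All other members and the passengers wait at $a$. At time $t^*-3K2^j$ everyone is there and learns the final state. They walk to its anchor $b=z(v)$ and wait until $t^*$.

*A dominant point $c$.* By Lemma 5.2, the subteam of $c$ can start at $a$ immediately. It carries out its two subcalls without a break, ends at a node $b$, and waits there until $t^*$. All passengers and unallocated members of $X$ accompany it as passengers. By induction and Lemma 5.2, $b\in C\cap\theta_{z(v)}$ in the final state.

If $N+P=1$, the party is empty and we are done. Otherwise, Lemma 5.1 provides $h$ unallocated members, whom we call *guides*. We show that they can bring the party to $b$.

Put $X_0=X$. Whenever $X_i$ has a dominant point, let $X_{i+1}$ be the second subcall at that point. This gives a sequence $X_0,\dots,X_r$, where $1\le r\le j$ and $X_r$ has no dominant point. Let $X_i$ start at the node $a_i$ at time $t_i$, so that $a_0=a$, and write $\delta_i=K2^{j-i}$.

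By construction every $X_i$ ends at $b$, no later than $t^*$. A guide who has not yet left is a passenger of each $X_i$ with $i\ge1$, and so learns $a_0,a_1,\dots$ in turn. By Lemma 4.4 and the lower bound on $\tau$,

$$t_i\le t^*-20\delta_i,\qquad d(a_i,b)\le\delta_i,\qquad d(a_{i-1},a_i)\le\delta_{i-1}=2\delta_i.$$

Let $q=\min(r,h-1)$. For $1\le i\le q$, guide $i$ leaves $a_i$ at time $t_i$ and walks to $a_{i-1}$. It arrives by time $t^*-18\delta_i\le t^*-3\delta_{i-1}$. At time $t^*-3\delta_{i-1}$ it joins the party and leads it to $a_i$, arriving by time $t^*-4\delta_i$. Starting from (5.2), we see inductively that the party is at $a_i$ by time $t^*-3\delta_i$ for every $i\le q$.

Guide $q+1$ makes the last connection.

- If $q=r$, it learns $b$ at $a_r$ as a passenger of $X_r$. This happens by time $t^*-3\delta_r$, by the protocol for calls without a dominant point. It then stays at $a_r$.
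- If $q=h-1<r$, then $j\ge h$. The guide stays with the subteam until $X_1$ ends at $b$. Since $N+P\ge2$, we have $m-m_c\ge1$, and so $\ln(m/m_c)\ge1/k\ge2^{-h}$. By (5.1), at least $20K2^{j-h}=10\delta_q$ rounds remain. The guide walks to $a_q$, arriving by time $t^*-9\delta_q$.

In both cases this guide knows $b$ and meets the party at $a_q$ at time $t^*-3\delta_q$. They reach $b$ before $t^*$. All members are then together, and their combined information determines the final state. ∎

### 5.3 Proofs of the main results

*Proof of Theorem 2.2.* For $k<32$, depth-first search suffices. So let $k\ge32$.

We first reduce the degrees. Replace each node with $g>k$ children by a downward path of $\lceil g/(k-1)\rceil$ nodes, each of which receives at most $k-1$ of these children. This adds at most $n/(k-1)$ nodes in total. The resulting tree $T'$ has at most $k$ children per node, at most $2n$ nodes, and height at most $D+2n/k$.

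The algorithm runs in phases $J=0,1,2,\dots$. In phase $J$, let $\mathcal T$ be $T'$ with a stem of $2^J$ nodes attached above $\rho$. A robot simulates crossing an added edge by waiting for one round. Robots at the same node of $\mathcal T$ are then at the same node of $T$, so a face-to-face protocol on $\mathcal T$ can be run on $T$.

Each phase starts afresh with the initial call of level $J$. In the initial state the anchor is $\rho$, where all robots stand. By Proposition 5.3 they carry out the call, with $h$ robots as passengers, and end together knowing the final state. They return to $\rho$, and stop if $\rho$ is finished. In that case every node has been visited.

Phase $J$ takes $O(2^J\log k)$ rounds. By Corollary 4.6, it can leave $\rho$ unfinished only if $2^J=O((n/k+D)\log k)$. Summing the geometric series gives $O((n/k+D)\log^2k)$ rounds. ∎

*Proof of Corollary 2.3.* Call a node of $T$ *known* if it is the root or a child of a scanned node. For $k<32$, the robots follow depth-first search together until $k$ nodes are known, which takes $O(1)$ rounds.

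Otherwise, run the phases above until one ends with at least $k$ known nodes. Suppose that phase $J$ ends with fewer. Then $\rho$ is unfinished, and no node of $T$ with more than $k$ children has been scanned. So no node added by the degree reduction is scanned or in the core. Corollary 4.6 applies with $s<k$ and $H\le D$, and gives $2^J=O(D\log k)$. The phases thus take $O(D\log^2k)$ rounds in total.

In either case the robots are now together, and robot $i$ walks to the $i$-th known node in at most $2D$ further rounds. ∎
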